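\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\BA}{\mathbb A}\newcommand{\BB}{\mathbb B}\newcommand{\BC}{\mathbb C}
\newcommand{\BF}{\mathbb F}\newcommand{\BP}{\mathbb P}\newcommand{\BT}{\mathbb T}
\newcommand{\BW}{\mathbb W}\newcommand{\BZ}{\mathbb Z}\newcommand{\Ga}{\mathbb G_a}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\CA}{\mathcal A}\newcommand{\CB}{\mathcal B}\newcommand{\CC}{\mathcal C}
\newcommand{\CE}{\mathcal E}\newcommand{\CF}{\mathcal F}\newcommand{\CG}{\mathcal G}
\newcommand{\CH}{\mathcal H}\newcommand{\CL}{\mathcal L}\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}\newcommand{\CO}{\mathcal O}\newcommand{\CP}{\mathcal P}
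\newcommand{\CR}{\mathcal R}\newcommand{\CS}{\mathcal S}\newcommand{\CV}{\mathcal V}
\newcommand{\CW}{\mathcal W}\newcommand{\CX}{\mathcal X}\newcommand{\CZ}{\mathcal Z}
\newcommand{\fd}{\mathfrak d}\newcommand{\fp}{\mathfrak p}
\newcommand{\sF}{\mathsf F}\newcommand{\se}{\mathsf e}\newcommand{\bx}{\mathbf x}
\newcommand{\Sht}{\mathrm{Sht}}\newcommand{\NT}{\mathrm{NT}}\newcommand{\ad}{\mathrm{ad}}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\GL}{\mathrm{GL}}\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Or}{\mathrm{or}}\newcommand{\cyc}{\mathrm{cyc}}\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\pair}[1]{\langle #1\rangle}\newcommand{\ta}{{}^\tau}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\rank}{rank}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Nm}{Nm}
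\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{The Gross-Zagier-Zhang formula for Artin twists over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For non-isotrivial elliptic curves over global function fields of odd characteristic, we extend the Gross-Zagier-Zhang formula from ring class characters to all orthogonal Artin representations. When the twisted $L$-function has a simple zero, we construct a point over the field cut out by the representation, which need not be solvable, and compute its N\'eron-Tate height. The point is a quotient of CM cycles on moduli spaces of shtukas with many legs. As an application, the Birch and Swinnerton-Dyer conjecture holds for every self-dual Artin twist of analytic rank $1$.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Let $A$ be an elliptic curve over a global field $F$. Let $\sigma$ be a complex representation of the Galois group $G$ of a finite Galois extension $L/F$, and put $A(\sigma)=(A(L)\otimes\sigma)^G$. The twisted Birch and Swinnerton-Dyer conjecture predicts that
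\begin{equation}\label{BSD}
\dim A(\sigma)=\ord_{s=1}L(s,A,\sigma).
\end{equation}
For orthogonal $\sigma$, the functional equation often forces a zero at $s=1$. If this zero is simple, where does the predicted point come from?

For dihedral $\sigma$ one uses CM points. Their heights were computed over $\mathbb Q$ by Gross and Zagier \cite{GZ}, and in general over totally real fields by Yuan, S.~Zhang and W.~Zhang \cite{YZZ}. Over function fields, after a first case due to R\"uck and Tipp \cite{RT}, Qiu \cite{Qiu} proved the formula with arbitrary ramification. He deduced \eqref{BSD} for dihedral twists of analytic rank $1$.

Applied over subfields of $L$, Qiu's formula reaches the representations induced from dihedral ones. Most representations are not of this form. Examples are the $3$-dimensional representations of $A_5$ and the standard representation of $S_n$ for $n\geq5$. Such a $\sigma$ does occur in an induced representation, but the CM point vanishes as soon as another constituent has a zero as well.

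In this paper we construct the missing points and prove a formula for their heights, for every orthogonal $\sigma$ over a function field of odd characteristic. There is no condition on the ramification, on the group $G$, or on the other representations of $G$.

\subsection{Main results}

\subsubsection{$L$-functions and heights}\label{setup}
Let $F$ be the function field of a smooth projective geometrically connected curve $X$ over $k=\BF_q$, of characteristic $p>2$. Let $A/F$ be an elliptic curve with split multiplicative reduction at a place $\infty$. Every non-isotrivial curve has a quadratic twist of this kind, and the quadratic character can be absorbed in $\sigma$. Fix a prime $\ell\ne p$ and an isomorphism $\BC\simeq\Ql$.

Let $\CA_L$ be the minimal elliptic surface of $A_L$. Let $M_L\subset H^2(\CA_L\otimes_k\bar k,\Ql(1))$ be the orthogonal complement of the components of the zero section and of the fibres. Put $M_\sigma=(M_L\otimes\sigma)^G$. If $\sF$ is the geometric Frobenius, then
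$$L(s,A,\sigma)=\det(1-q^{1-s}\sF\mid M_\sigma).$$
Let $T_\sigma\subset M_\sigma$ be the generalized $1$-eigenspace of $\sF$. It contains $A(\sigma)$, and its dimension $r=r(\sigma)$ is the order of vanishing at $s=1$. Put $L^*(\sigma)=L^{(r)}(1,A,\sigma)/r!$.

An element of $\det T_\sigma$ is \emph{algebraic} if, as an alternating tensor, it is the class of a cycle on $(\CA_L\otimes_k\bar k)^r$ with coefficients in $\sigma^{\otimes r}$. For $r=1$, the algebraic elements are exactly the points in $A(\sigma)$.

Let $\sigma$ be orthogonal, that is, equipped with an invariant nondegenerate symmetric form. The product of this form with the intersection form, multiplied by $-\log q/|G|$, is nondegenerate on $T_\sigma$. It extends the N\'eron-Tate pairing on $A(\sigma)$. We write $\pair{\cdot,\cdot}_\NT$ for it and for the induced form on $\det T_\sigma$.

\subsubsection{CM data}
A \emph{CM datum} $\fd=(K,E,\Omega)$ consists of a finite separable extension $K/F$, a quadratic field extension $E/K$, and a character $\Omega$ of $E^\times\BA_K^\times\backslash\BA_E^\times$. The representation $\sigma_\fd=\Ind_E^F\Omega$ is orthogonal, and we identify it with $\Ind_E^F\Omega^{-1}$. We call $\fd$ \emph{odd} if $r(\sigma_\fd)=1$. We call it \emph{even} if all places of bad reduction of $A_K$ split in $E$. In the even case $r(\sigma_\fd)$ is even, and we do not restrict its size.

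For even $\fd$, let $\pi$ be the cuspidal representation of $\PGL_2(\BA_K)$ attached to $A_K$. For odd $\fd$, let $\pi$ be its transfer to the incoherent quaternion algebra given by the local root numbers. Let $\alpha(\phi,\varphi)$, for $\phi,\varphi\in\pi\simeq\tilde\pi$, be the product over all places of the normalized local periods
$$\frac{L(1,\eta_v)L(1,\pi_v,\ad)}{L(2,1_{K_v})L(1/2,\pi_v,\Omega_v)}\int_{E_v^\times/K_v^\times}(\pi_v(t)\phi_v,\varphi_v)\,\Omega_v(t)\,dt .$$
Here $\eta$ is the character of $E/K$, and measures and pairings are those of \cite[1.2]{Qiu}. The form $\alpha$ is nonzero. Put
$$c_\fd(\phi,\varphi)=\frac{L(2,1_K)\,\alpha(\phi,\varphi)}{L(1,\pi,\ad)}\cdot\begin{cases}1/(4L(1,\eta)^2)&\fd\text{ odd},\\ 1/2&\fd\text{ even}.\end{cases}$$

For odd $\fd$, Qiu's formula \cite[Theorem 1.2.1]{Qiu} concerns CM points $P_\Omega(\phi)$ and $P_{\Omega^{-1}}(\varphi)$. We regard them as elements of $T_{\sigma_\fd}$, compatibly with heights. The formula then reads
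\begin{equation}\label{CMformula}
\pair{P_\Omega(\phi),P_{\Omega^{-1}}(\varphi)}_\NT=c_\fd(\phi,\varphi)\,L^*(\sigma_\fd).
\end{equation}
For even $\fd$, we define elements $P_\Omega(\phi),P_{\Omega^{-1}}(\varphi)\in\det T_{\sigma_\fd}$ from Heegner-Drinfeld cycles in \ref{defP}. We shall prove \eqref{CMformula} for them too.

\subsubsection{The formula}
Call an orthogonal representation $\nu$ \emph{auxiliary} if it is a sum of representations with $r=0$ and of representations $\xi\oplus\xi^\vee$. Fix $1_\nu\in\det T_\nu$ with $\pair{1_\nu,1_\nu}_\NT=1$. A \emph{CM presentation} of $\sigma$ is an isometry of representations
\begin{equation}\label{pres}
\sigma\oplus\nu^-\oplus\bigoplus_{i\in I^-}\sigma_{\fd_i}\simeq\nu^+\oplus\bigoplus_{i\in I^+}\sigma_{\fd_i},
\end{equation}
where $\nu^\pm$ are auxiliary and each $\fd_i$ is odd or even. Choose vectors $\phi=(\phi_i)$ and $\varphi=(\varphi_i)$ with $c_i:=c_{\fd_i}(\phi_i,\varphi_i)\neq0$. By \eqref{CMformula}, all $P_{\Omega_i}(\phi_i)$ are nonzero. So there is a unique $P_\sigma(\phi)\in\det T_\sigma$ with
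\begin{equation}\label{defPsigma}
P_\sigma(\phi)\wedge1_{\nu^-}\wedge\bigwedge_{i\in I^-}P_{\Omega_i}(\phi_i)=1_{\nu^+}\wedge\bigwedge_{i\in I^+}P_{\Omega_i}(\phi_i).
\end{equation}
Define $P'_\sigma(\varphi)$ in the same way from the $P_{\Omega_i^{-1}}(\varphi_i)$.

\begin{thm}[The Gross-Zagier-Zhang formula for Artin twists]\label{main}
Every orthogonal Artin representation $\sigma$ has a CM presentation. For any CM presentation, $P_\sigma(\phi)$ and $P'_\sigma(\varphi)$ are algebraic, and
$$\pair{P_\sigma(\phi),P'_\sigma(\varphi)}_\NT=\frac{L^{(r)}(1,A,\sigma)}{r!}\cdot\frac{L^*(\nu^-)}{L^*(\nu^+)}\cdot\frac{\prod_{i\in I^+}c_i}{\prod_{i\in I^-}c_i},\qquad r=r(\sigma).$$
In particular, if $r=1$, they are nonzero points in $A(\sigma)$.
\end{thm}

For $\sigma=\sigma_\fd$ with $\fd$ odd and the tautological presentation, this is Qiu's formula. The auxiliary factors play the role of the value $L(1,A,\eta)$ in the classical formula.

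\subsubsection{The Birch and Swinnerton-Dyer conjecture}

\begin{thm}\label{thmBSD}
Let $A$ be any elliptic curve over a global function field of odd characteristic, and let $\sigma$ be any self-dual Artin representation. If $\ord_{s=1}L(s,A,\sigma)=1$, then $\dim A(\sigma)=1$.
\end{thm}

All representations of $S_n$ and of $A_5$ are self-dual. So for these groups the theorem covers every twist of analytic rank $1$. It also gives the full conjecture for curves $A_L$ of possibly large rank; see Corollary \ref{corfull}.

\subsection{Strategy}
CM presentations come from Serre's induction theorem and a nonvanishing result for quadratic twists. Even when $r(\sigma)=1$, we have no control of the orders of vanishing of the even data which occur. So most of the work goes into the following step.

\begin{thm}\label{even}
For every even CM datum, $P_\Omega(\phi)$ and $P_{\Omega^{-1}}(\varphi)$ are algebraic and satisfy \eqref{CMformula}.
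\end{thm}

\subsubsection{Algebraicity}
A Heegner-Drinfeld cycle lives on a space of shtukas with $r$ legs, and we must move it to $A^r$. The tensor product of three rank $2$ shtukas is a symplectic shtuka of rank $8$, provided that each leg belongs to exactly two factors. We attach an algebraic theta class to it. This class splits off the legs two at a time, and ends at a product of Drinfeld modular curves. It is nonzero because it degenerates to the Shimizu lift when the legs collide.

\subsubsection{Heights}
For $r=0$, \eqref{CMformula} is the Waldspurger formula \cite[Theorem 1.2.3]{Qiu}. The cycles for different $r$ satisfy Clifford relations. These imply that the ratio of the two sides of \eqref{CMformula} satisfies congruences when $\Omega$ is twisted by characters of $\ell$-power order. We choose the twists so that the formula is already known for them.

\subsection{Structure of the paper}
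Part 1 constructs the modular parametrization of $A^r$. We recall the cohomology of shtukas in Section \ref{secsht}, define theta classes in Section \ref{sectheta}, and prove algebraicity in Section \ref{secalg}. Part 2 proves Theorem \ref{even}, with the relations in Section \ref{secCM} and the congruences in Section \ref{seccong}. Part 3 proves Theorems \ref{main} and \ref{thmBSD}.

\subsection{Related works}

\subsubsection{}
Heegner-Drinfeld cycles and their higher derivative formula are due to Yun and W.~Zhang \cite{YZ1,YZ2}, for trivial $\Omega$ and squarefree level. Bieker \cite{Bie} treats deeper level. The Clifford relations, as a characterization of a sequence of tensors, go back to Yun and W.~Zhang. They are developed by Liu and Wang \cite{LiW}.

Logan and Weinstein \cite{LoW} conjectured that $A^r$ is parametrized by shtukas, and proved this in examples. They also pointed out that it should make the determinant of the Selmer group algebraic. In Section \ref{secalg} we prove the form of their conjecture that we need.

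\subsubsection{}
Our theta classes draw on the geometric Weil representation \cite{GH,LL}, the Maslov form of Thomas \cite{Tho}, and unipotent Deligne-Lusztig varieties as in \cite{BW}. Theta series have been used to construct cycles in \cite{FYZ} and Hodge classes in \cite{IP}. The rank $8$ space is suggested by relative Langlands duality \cite{BZSV}. Section \ref{seccong} is in the spirit of Kolyvagin's method, of the pairings of Mazur and Tate \cite{MT}, and of \cite{KN}. The reduction to dihedral representations follows the pattern of \cite{Ser,Del}, and the moment method in Section \ref{secpres} is due to Katz \cite{Kat}.

\subsubsection{}
We fall short of the rank $1$ case of \eqref{BSD} for all Artin twists in two respects. Our theta classes require $p\neq2$. And we construct no point when $\sigma$ is irreducible and not self-dual. We also do not treat the higher dimensional abelian varieties allowed in \cite{Qiu}.

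\subsection{Notations}
Let $\BA=\BA_F$. For a $k$-scheme $U$, put $\bar U=U\otimes_k\bar k$. For an object over a $k$-scheme $B$, a left superscript $\tau$ denotes the pullback by the $q$-Frobenius of $B$.

Let $V$ be the Tate module of $A$ tensored with $\Ql$, so that $V^\vee=H^1(A)$. By Igusa \cite{Igu}, its geometric monodromy is open in $\SL_2(\BZ_\ell)$, and is all of it for large $\ell$. In Parts 1 and 2, $\pi$ is the representation of $\PGL_2(\BA)$ attached to $A$. It is not isomorphic to a nontrivial twist of itself.

Spaces of shtukas are not of finite type. Their cohomology with compact support is the direct limit over quasi-compact open substacks, and their ordinary cohomology is the inverse limit. Such an open substack is a scheme at deep enough level. Cycles are locally finite and have complex coefficients.

\part{Modular parametrizations}

\section{Shtukas}\label{secsht}
We define a class $\omega_r(\phi)$ for every $\phi\in\pi$, and compare these classes as $r$ varies.

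\subsection{Moduli spaces}\label{moduli}
Let $r\geq0$ be even. Let $N\subset X$ be a nonempty finite subscheme, and let $U\subset X-N$ be a dense open subset where $A$ has good reduction. Let $\Sht^r$ be the stack over $\bar k$ of $\PGL_2$-shtukas
$$\CV_0\subset\CV_1\subset\dots\subset\CV_r\simeq\ta\CV_0$$
with level $N$. Here the $\CV_i$ are rank $2$ bundles up to twist, and $\CV_i/\CV_{i-1}$ has length one at the leg $x_i\in U$. The map $\fp:\Sht^r\to\bar U^r$ is separated and smooth of relative dimension $r$ \cite{Laf,YZ1}. The group $\PGL_2(\BA)$ acts in the limit over $N$ and $U$. We use three constructions.

(1) The partial Frobenius $\cyc$ sends a shtuka to $\CV_1\subset\dots\subset\CV_r\subset\ta\CV_1$. Its $r$-th power is the Frobenius.

(2) Let $Z_i$ be the locus where $x_i=x_{i+1}$ and $\CV_{i+1}=\CV_{i-1}(x_i)$. It is a $\BP^1$-bundle over $\bar U\times\Sht^{r-2}$. Write $\int_i$ for integration along its fibres.

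(3) Let $b_i:\widetilde{\Sht}{}^r\to\Sht^r$ parametrize a second bundle $\CV_i'$ between $\CV_{i-1}$ and $\CV_{i+1}$, with the two legs in the opposite order. Let $s_i$ be the involution exchanging $\CV_i$ and $\CV_i'$. On the local model, $b_i$ and $b_is_i$ form the Atiyah flop. Thus $b_i$ is the blow-up of $Z_i$. Its exceptional divisor is a $\BP^1\times\BP^1$-bundle over $\bar U\times\Sht^{r-2}$, with normal bundle of bidegree $(-1,-1)$. Let $j_i$ be the inclusion of this divisor.

\subsection{Cohomology}
Put $\CH^j=R^j\fp_!\Ql$, and let $\pi^N\subset\pi$ be the space of vectors of level $N$.

\begin{thm}[V.~Lafforgue, Xue, Lafforgue-Zhu]\label{coh}
There is a spherical Hecke operator $\se$, supported away from any given finite set of places and acting by $1$ on $\pi^N$, with the following property. After its support is removed from $U$, it projects each $\CH^j$ onto the generalized eigenspace of $\pi$. We have $\se\CH^j=0$ for $j\neq r$, and
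$$\se\CH^r\simeq\pi^N\otimes(V^\vee)^{\boxtimes r}.$$
These isomorphisms are compatible with changes of level and with $\PGL_2(\BA)$. Under them, $s_i$ acts over $x_i\neq x_{i+1}$ by the transposition, and $\cyc$ acts by the cyclic permutation combined with $\mathrm{Frob}^*V\simeq V$. The map $\int_i$ is the contraction of the factors $i,i+1$ by a fixed nonzero multiple of the Weil pairing.
\end{thm}

\begin{proof}
The $\CH^j$ are ind-lisse \cite{Xue2}, so we may work at the generic point. By \cite{Xue1}, the kernel of the constant term map is finite dimensional, and this map carries spherical Hecke operators to their Satake transforms. These act through the group algebra of the ray class group of conductor $N$, which is finite over the image of the Hecke algebra.

The eigenvalues of $\pi$ are not Eisenstein. So some Hecke operator vanishes in this group algebra and acts by $1$ on $\pi^N$. It maps all the cohomology into the finite dimensional kernel. Multiplying it by an operator which projects that kernel onto the generalized eigenspace of $\pi$, we get $\se$.

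This eigenspace is the summand of the elliptic parameter $V^\vee(1/2)$, whose centralizer is the centre of $\SL_2$. The main result of \cite{LZ} describes it as stated, compatibly with fusion, with morphisms of representations of $\SL_2^r$, and with the Galois action at each leg. These are the listed compatibilities. No signs occur, because we use unshifted constant sheaves.
\end{proof}

For a local system $\CG$ on $\bar U^r$, put $H^j_!(\Sht^r,\CG)=H^j(\bar U^r,R\fp_!\Ql\otimes\CG)$. By the \emph{$\pi$-part} of a cohomology group we mean the part where $\se-1$ is nilpotent. By the Leray spectral sequence, it is cut out by a polynomial in $\se$, and
\begin{equation}\label{leray}
H^j_!(\Sht^r,\CG)_\pi=\pi^N\otimes H^{j-r}(\bar U^r,(V^\vee)^{\boxtimes r}\otimes\CG).
\end{equation}
Let $\omega_r(\phi)\in H^r_!(\Sht^r,V^{\boxtimes r})_\pi$ correspond to $\phi\otimes\mathrm{id}$. In particular $\omega_0(\phi)=\phi$.

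Let $\delta\in(V\otimes V)(-1)$ be dual to the Weil pairing; its sign is fixed in Proposition \ref{clifford}. Multiplying $\omega_r$ by the $(r/2)$-th power of a constant, we arrange that
\begin{equation}\label{annih}
\textstyle\int_i\omega_r(\phi)=\omega_{r-2}(\phi)\otimes\delta .
\end{equation}

\begin{lem}\label{flop}
We have $\cyc^*\omega_r=\omega_r$ and
$$s_i^*b_i^*\omega_r=b_i^*\omega_r+j_{i*}(\omega_{r-2}\otimes\delta).$$
\end{lem}

\begin{proof}
The first identity follows from Theorem \ref{coh} and \eqref{leray}. By the blow-up formula, $s_i^*b_i^*\omega_r=b_i^*\omega'+j_{i*}\gamma$. Here $\omega'$ and $\gamma\in H^{r-2}_!(Z_i,V^{\boxtimes r}(-1))$ lie in the $\pi$-parts. The generic fibre shows that $\omega'=\omega_r$.

The $\pi$-part for $\bar U\times\Sht^{r-2}$ vanishes in degree $r-4$. So $\gamma$ is pulled back from that space. Now integrate along the ruling contracted by $b_is_i$. This gives $0=\int_i\omega_r-\gamma$, and we conclude by \eqref{annih}.
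\end{proof}

Let $\bx$ be a geometric generic point of $X^r$. Where all legs coincide, each $g\in\Sht^0$ gives a subvariety $(\BP^1)^{r/2}_g$ of the fibre of $Z_1\cap Z_3\cap\cdots$. By \eqref{annih},
\begin{equation}\label{recover}
\int_{(\BP^1)_g^{r/2}}\omega_r(\phi)=\phi(g)\,\delta^{\otimes r/2}.
\end{equation}

\begin{lem}\label{recog}
The map $\phi\mapsto\omega_r(\phi)$ identifies $\pi^N$ with $H^r(\Sht^r,V^{\boxtimes r})_\pi$. It also identifies $\pi^N$ with the space of classes in $H^r(\Sht^r_\bx)_\pi\otimes V^{\boxtimes r}$ fixed by an open subgroup of the Galois group.
\end{lem}

\begin{proof}
The representation $V^{\boxtimes r}$ is irreducible under every open subgroup of the geometric Galois group. So by Poincar\'e duality and Theorem \ref{coh}, both targets have dimension at most $\dim\pi^N$. The first map is injective by \eqref{recover}. The class $\omega_r(\phi)$ defines a morphism from $\CH^r$ to a local system, which vanishes if it vanishes at $\bx$. So the second map is injective too.
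\end{proof}

\section{Theta classes}\label{sectheta}
We attach algebraic classes to chains of Lagrangians which are closed up by the Frobenius. Tate twists are omitted in this section. Fix a nontrivial character $\psi$ of $k$.

\subsection{Chains of Lagrangians}
Let $W$ be a finite dimensional symplectic space over $k$. Let $H=W\times\Ga$ be the algebraic group with law $(w,t)(w',t')=(w+w',t+t'+\frac12\pair{w,w'})$. Let $\CS_W$ be the irreducible representation of $H(k)$ with central character $\psi$.

Let $B$ be a normal $\bar k$-scheme. A \emph{chain} over $B$ is a sequence of Lagrangian subbundles $\Lambda_0,\dots,\Lambda_r\subset W\otimes\CO_B$ such that all $\Lambda_{i-1}+\Lambda_i$ are subbundles. Its \emph{length} is $m=\sum_i\rank\Lambda_i/(\Lambda_{i-1}\cap\Lambda_i)$, which we assume to be even. The quotients of $\Lambda_{i-1}$ and $\Lambda_i$ by their intersection are dual to each other. Taking determinants, we get an isomorphism
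$$\kappa:\det\Lambda_0\otimes\det\Lambda_r\simeq\CR^{\otimes2},\qquad \CR=\bigotimes_{i=1}^r\det(\Lambda_{i-1}\cap\Lambda_i)\otimes\bigotimes_{i=1}^{r-1}(\det\Lambda_i)^{-1}.$$

The chain is \emph{closed} if $\Lambda_r=\ta\Lambda_0$. In that case let $f:\CX\to B$ parametrize sequences of cosets $h_i\Lambda_i\in H/\Lambda_i$ such that each consecutive pair lies in $H/(\Lambda_{i-1}\cap\Lambda_i)$, and $h_r\Lambda_r=\ta(h_0\Lambda_0)$. The group $H(k)$ acts on $\CX$. There is a section $o:B\to\CX$ given by $h_i=1$.

\begin{lem}\label{heis}
(1) The map $f$ is smooth of relative dimension $m$. The $\psi$-part of $Rf_*\Ql$ is $\CS_W\otimes\Or[-m]$ for a local system $\Or$ of rank $1$, and it commutes with base change.

(2) The local system $\Or$ is isomorphic to the sign local system of the double cover which classifies isomorphisms $(\det\Lambda_0)^{\otimes(q+1)/2}\simeq\CR$ with square $\kappa$.

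(3) If $B$ is a smooth variety over an algebraically closed field and $\Or$ is trivial, then all classes in $H^m(\CX)_\psi$ are algebraic.
\end{lem}

\begin{proof}
(1) Locally on $B$, some $k$-rational Lagrangian $Y$ is transversal to $\Lambda_0$, hence to $\Lambda_r$. One can take a coordinate Lagrangian for a symplectic basis. Then $H/\Lambda_0=Y\times\Ga=H/\Lambda_r$.

A sequence of adjacent cosets starting at $\Lambda_0$ is given by $h_i=y_0\cdots y_{i-1}$ with $y_j\in\Lambda_j$. Choose $y_r\in\Lambda_r$ with $\sum y_j\in Y$. Such sequences are thus parametrized by the vector bundle
$$\CP=\ker\Big(\bigoplus_{i=0}^r\Lambda_i\to W/Y\Big)\Big/\bigoplus_{i=1}^r(\Lambda_{i-1}\cap\Lambda_i)$$
of rank $m$. The last coset is $(\sum y_j,Q(y))$, where $Q(y)=\frac12\sum_{i<j}\pair{y_i,y_j}$. So $\CX$ is the pullback of the Lang isogeny of $Y\times\Ga$ under this map $\CP\to Y\times\Ga$.

The form $Q$ is nondegenerate (compare \cite{Tho}). Indeed, its polarization is $\sum_j\pair{u_j,y_j'}$ with $u_j=\sum_{i<j}y_i$. If $y$ is in the radical, there is $u\in Y$ with $u_j-u\in\Lambda_j$ for all $j\le r$. Taking $j=0$ gives $u=0$. Then $u_j\in\Lambda_{j-1}\cap\Lambda_j$ and $\sum y_j\in\Lambda_r\cap Y=0$. So $y=0$ in $\CP$.

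The $\psi$-part of $Rf_*\Ql$ is therefore a sum of quadratic Gauss sums, one for each character of $Y(k)$. After completing the square, each is \'etale locally constant, of rank $1$ and in degree $m$. Since $|Y(k)|=\dim\CS_W$, this proves (1).

We record two standard facts on the summand of the trivial character. It is the discriminant local system of $Q$. If $J\subset\CP$ is a maximal isotropic subbundle, it is generated by the $\psi$-part of the class of $J\times\{0\}\subset Y(k)\backslash\CX$; the generators for $J$ and $J_1$ differ by $(-1)^{\rank J/(J\cap J_1)}$.

(2) Since $B$ is normal, we may work on an open set as above. There $\det\Lambda_0$ and $\det\Lambda_r$ are trivialized by a rational basis of $W/Y$, so $\kappa$ is a section of $\CR^{\otimes2}$. We must identify the cover of its square roots with the discriminant cover of $Q$.

Both covers are defined on the smooth irreducible variety of all chains with the given ranks and with $\Lambda_0,\Lambda_r$ transversal to $Y$, closed or not. So we may assume that every $\Lambda_i$ is transversal to $Y$. Then $\Lambda_i$ is the graph of a symmetric matrix $S_i$. Up to a constant, $Q$ is the sum of the nondegenerate quotients of the forms $S_i-S_{i-1}$. These are also, up to sign, the pairings that define $\kappa$.

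(3) Let $B$ be connected. By (1), $H^m(\CX)_\psi\simeq\CS_W$ is unchanged by any connected \'etale base change. A subbundle $J$ exists over a finite \'etale cover of a dense open set. Push its class forward and take the closure. This gives one nonzero algebraic class, and its translates under $H(k)$ span.
\end{proof}

A trivialization of $\Or$ defines the \emph{theta class}
$$\Theta:\CS_W\to H^m(\CX)\xrightarrow{o^*}H^m(B).$$
In the situation of Lemma \ref{heis} (3), its values are algebraic.

\subsection{Two computations}

\begin{lem}\label{delete}
Let $0<i<r$. Suppose that $\Lambda_i^\circ=\Lambda_i\cap\Lambda_{i-1}+\Lambda_i\cap\Lambda_{i+1}$ is a subbundle of $\Lambda_i$ of corank $d$. Suppose also that deleting $\Lambda_i$ leaves a closed chain of length $m-2d$, whose invariants we mark by $\flat$. Then there is a canonical isomorphism $\Or^\flat\simeq\Or$, under which
$$\Theta=c_d(\Lambda_i/\Lambda_i^\circ)\cup\Theta^\flat .$$
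\end{lem}

\begin{proof}
Three consecutive cosets can be written $h\Lambda_{i-1},h\Lambda_i,hy\Lambda_{i+1}$, where $y\in\Lambda_i$ is well defined modulo $\Lambda_i^\circ$. Let $\CX^\circ\subset\CX$ be the locus $y\in\Lambda_i^\circ$. It contains the section $o$, and it maps to $\CX^\flat$.

Locally, $\CX^\circ$ comes from a subbundle $\CP^\circ\subset\CP$ of corank $d$, and its map to $\CX^\flat$ comes from a linear surjection $\CP^\circ\to\CP^\flat$. This surjection preserves $Q$, and its kernel has rank $d$. So the inverse image of a maximal isotropic subbundle of $\CP^\flat$ is maximal isotropic in $\CP$. Hence pullback to $\CX^\circ$, followed by the Gysin map, is an isomorphism on $\psi$-parts. The normal bundle of $\CX^\circ$ is $\Lambda_i/\Lambda_i^\circ$, and the self-intersection formula finishes the proof.
\end{proof}

A closed chain is \emph{split} if $W=W'\oplus W''$ for rational Lagrangians, and $\Lambda_i=\Lambda_i'\oplus\Lambda_i''$ accordingly. We then realize $\CS_W$ on functions on $W''(k)$. Define $\CX'$ and $\CX''$ like $\CX$, using cosets in the vector groups $W'$ and $W''$. Every $t\in W''(k)$ gives a section $[t]$ of $\CX''$.

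\begin{lem}\label{split}
For a split chain, $\Or$ has a canonical trivialization, for which
$$\Theta(\Phi)=\sum_{t\in W''(k)}\Phi(t)\,o^*[t].$$
In Lemma \ref{delete}, these trivializations agree up to a sign which depends only on the rank of the $W'$-part of $\Lambda_i/\Lambda_i^\circ$.
\end{lem}

\begin{proof}
The map $\CX\to\CX'\times_B\CX''$ is a torsor under the centre of $H(k)$. Over $\CX'\times[0]$ it has a section $\CZ$, given by $h_i\in W'$.

In the proof of Lemma \ref{heis}, take $Y=Y'\oplus Y''$ compatible with the splitting. Then $\CP=\CP'\oplus\CP''$ with both summands isotropic, and $\CZ$ is a $Y'(k)$-torsor over $\CP'\times\{0\}$. So the $\psi$-part of $[\CZ]$ is nonzero in each fibre. It is invariant under $W'(k)$, and we let it correspond to the delta function at $0$. Its translates by $W''(k)$ give the formula. The last assertion follows from the sign rule for maximal isotropic subbundles.
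\end{proof}

\subsection{Symplectic shtukas}\label{sympl}
Let $\BW$ be a free symplectic $\BA$-module of finite rank. A fixed rational differential and the sum of residues give a $k$-valued form on it. Let $x_1,\dots,x_r$ be maps $B\to\Spec F$. A \emph{symplectic shtuka} consists of
\begin{itemize}
\item symplectic bundles $\CW_0,\dots,\CW_r=\ta\CW_0$ on $\Spec F\times B$, where $\CW_i$ is a modification of $\CW_{i-1}$ of constant type at $x_i$;
\item a $\tau$-equivariant symplectic identification of their common adelic completion with $\BW\mathbin{\hat\otimes}\CO_B$.
\end{itemize}

Work on a quasi-compact open subset of $B$, and let $I\subset\BW$ be a small enough lattice. Put $W=I^\perp/I$, and let $\Lambda_i$ be the module of sections of $\CW_i$ that lie in $I^\perp$. It is the direct image of a vector bundle on $X\times B$ with no $H^1$. By Serre duality, $(\Lambda_i)$ is a closed chain in $W$. The relative positions of the $\Lambda_i$ are those of the $\CW_i$ at the legs.

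Replacing $I$ by a smaller lattice $I_1$ replaces $\CX$ by an $I/I_1$-torsor over it. So $\Or$ does not depend on $I$, and the maps $\Theta$ are compatible. In the limit, $\Theta$ is defined on the irreducible smooth representation of the Heisenberg group of $\BW$. The whole construction is functorial for symplectic automorphisms of $\BW$.

\section{Algebraicity}\label{secalg}
We prove that $\omega_r(\phi)$ is algebraic, by induction on $r$.

\subsection{A shtuka of rank 8}
Let $r\geq2$ be even. Take the strict henselization of $\bar X^r$ at the generic point of the small diagonal. Let $\mathsf S$ be its normalization in the algebraically closed field of $\bx$. At the closed point of $\mathsf S$, all legs equal a geometric generic point $x$ of $X$.

We define three towers $\CM_1,\CM_2,\CM_3$ over $\mathsf S$. They classify rank $2$ shtukas $\CV_1,\CV_2,\CV_3$, with level structures at all places and with fixed determinants $\CN_1,\CN_2,\CN_3$.
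\begin{itemize}
\item The shtuka $\CV_3$ has a lower modification at $x_{r-1}$ and an upper one at $x_r$.
\item If $r\geq4$, then $\CV_1$ has legs $x_1,\dots,x_{r-2}$ and $\CV_2$ has legs $x_1,\dots,x_r$. The modifications are upper at odd legs and lower at even legs. Put $\BB=\mathrm M_2(\BA)$.
\item If $r=2$, then $\CM_1$ and $\CM_2$ come from the Drinfeld modular curve $M$ for $\infty$, pulled back by $x_1$ and $x_2$. Let $\BB$ be the quaternion algebra over $\BA$ ramified only at $\infty$.
\end{itemize}
In the last case we use the following description of $M$ minus its cusps, with level structures at $\infty$ included \cite{Dri}, \cite[Section 8]{LRS}, \cite[2.1]{Qiu}. It classifies rank $2$ bundles $\CV$ on $\Spec F\times B$ with a lower modification $\ta\CV\subset\CV$ at the leg, whose adelic completion is identified with a fixed $\tau$-module. The endomorphism algebra of that module is $\BB$. The identification is taken modulo a uniformizer at $\infty$, and fixing the determinant removes this ambiguity.

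Rank $1$ shtukas are \'etale over their legs, so we may prescribe them at the closed point. There we take $\CN_1=\CN_2$, and we take both trivial if $r\geq4$. Put $\CN_3=\CN_1\otimes\CN_2^{-1}$. At finite level, each $\CM_j$ is either open and closed in the open modular curve, or finite \'etale over a space of \ref{moduli}.

Regard each $\CV_j$ as a chain with $r$ steps, some of which are identities. Then
$$\CW=\CH om(\CV_1,\CV_2)\otimes\CV_3$$
is a symplectic shtuka with $\BW=\BB\otimes\BA^2$. At each leg one of the three factors goes up and another goes down. So each step has length $2$, and $m=2r$. The theta class is defined on the Schwartz space $\CS(\BB)$. This space carries the Weil representation of $\SL_2(\BA)$, and the same group acts on $\CM_3$.

\subsection{Orientation}
The closed fibre of $\CM_3$ contains the lines $\BP^1_g$ for $g\in\SL_2(F)\backslash\SL_2(\BA)$. Let $\CM_3^\circ$ be the connected component of $\BP^1_1$. It contains the section $\CV_3=\CO\oplus\CN_3$, along which our chain is split. Put $B=\CM_1\times_{\mathsf S}\CM_2\times_{\mathsf S}\CM_3^\circ$.

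\begin{lem}\label{orient}
The component $\CM_3^\circ$ is stable under $\SL_2(\BA)$. The trivialization of $\Or$ along the split section extends to an $\SL_2(\BA)$-equivariant trivialization on $B$.
\end{lem}

\begin{proof}
Work in the closed fibre at level $D$. Consider the extensions of $\CO$ by $\CO$ with class $a\in H^1(\CO(-D))$, where $\ta a-a$ lies on the line which is killed in $H^1(\CO(x-D))$. These are shtukas; the middle term is the inverse image of $\CO(-x)$.

No nonzero $k$-rational differential vanishes at $x$. So the line lies in no rational hyperplane, and its inverse image under the Lang map is connected. This curve meets $\BP^1_g$ for all upper unipotent $g$. These elements and $\SL_2(F)$ generate $\SL_2(\BA)$, and $\SL_2(F)$ preserves $\BP^1_1$. The first assertion follows.

Next we show that $\Or$ is trivial. Since $B$ is normal, we may restrict to the fibre at $\bx$. By Lemma \ref{split} and the K\"unneth formula for $H^1(\,\cdot\,,\BZ/2)$, we may also fix $\CV_1$ and $\CV_2$. Then $\Lambda_i=H^0(\CE_i\otimes\CV_{3,i})$ for fixed rank $4$ bundles $\CE_i$ on $X_\bx$.

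Let $\CB$ be the stack of rank $2$ bundles with determinant $\CN_{3,0}$. Its units are constant and $\Pic\CB=\BZ$ \cite{Fal}. On $\CB$ we have
$$\det R\Gamma(\CE_0\otimes\CV)\simeq\det R\Gamma(\CV)^{\otimes4}.$$
Indeed, $\CE_0$ is filtered by line bundles, and twisting $\CV$ by a point changes $\det R\Gamma$ by a constant line. Choose a square root $\mu$ of the left side.

Let $\CC$ be the stack of chains $(\CV_{3,i})$ with the given legs and determinants, without the Frobenius condition and without level structure. The line $\CR$ and the isomorphism $\kappa$ are defined on $\CC$, by determinants of cohomology and residues at the legs. Write $\det\Lambda_0=\mu_0^{\otimes 2}$ and $\det\Lambda_r=\mu_r^{\otimes 2}$, using $\mu$ and its Frobenius conjugate.

The stack $\CC$ is an iterated $\BP^1$-bundle over $\CB$, so it has no nontrivial \'etale double cover. Hence $\kappa$ has a square root $\mu_0\otimes\mu_r\simeq\CR$. On shtukas, $\mu_r=\mu_0^{\otimes q}$, so $\mu_0\otimes\mu_r=(\det\Lambda_0)^{\otimes(q+1)/2}$. By Lemma \ref{heis} (2), $\Or$ is trivial.

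The trivialization along the split section thus extends uniquely. On each component of $B$, the group $\SL_2(\BA)$ multiplies it by a character. This group is perfect, so the character is trivial.
\end{proof}

\subsection{Nonvanishing}
Let $\pi^\BB$ be the transfer of $\pi$ to $\BB^\times$. The corresponding part of $H^1(M)$ is $\pi^\BB\otimes V^\vee$ \cite[Theorem 2.1.7]{Qiu}; we call it the $\pi$-part as well.

We use the Shimizu lift in the following form, which is a product of local statements \cite[Sections 4 and 13]{JL}, \cite{Shi}; see also \cite[2.2]{YZZ}. For $\Phi\in\CS(\BB)$ and a matrix coefficient $\mathsf c$ of $\pi^\BB$, there is a Whittaker function $\mathsf W$ of $\pi$ with
\begin{equation}\label{shimizu}
\mathsf W(\diag(a,1)g)=\int_{h\in\BB,\ \det h=a}(g\Phi)(h)\,\mathsf c(h)\,dh\qquad(a\in F^\times,\ g\in\SL_2(\BA)).
\end{equation}

\begin{prop}\label{nonzero}
There are $\Phi\in\CS(\BB)$ and compactly supported classes $u_j$ of middle degree on $\CM_{j,\bx}$, coming from the $\pi$-parts, such that
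$$\int_{B_\bx}\Theta(\Phi)\cup u_1\cup u_2\cup u_3\neq0.$$
\end{prop}

\begin{proof}
Compactly supported classes on the closed fibre extend over $\mathsf S$, and the integral is constant on $\mathsf S$. So we work in the closed fibre.

If $\CM_j$ has an even number $2d$ of legs, take $\phi_j\in\pi$ and let $u_j$ be the class of $\sum_g\phi_j(g)(\BP^1)^d_g$. It is pulled back from a Hecke eigenclass on $\Sht^{2d}$. If $\CM_j$ is a modular curve, let $u_j$ lift a class in the $\pi$-part of $H^1(M)$.

By Lemma \ref{orient}, the integral of $\Theta(\Phi)$ over $\BP^1_g\subset\CM_3$ is the integral of $\Theta(g\Phi)$ over $\BP^1_1$. We compute the latter.

\emph{The case $r\geq4$.} On our cycles $\Lambda_{i-1}=\Lambda_{i+1}$ for odd $i$. The $i$-th modification is parametrized by $\BP^1\times\BP^1$, on which $\Lambda_i/\Lambda_i^\circ\simeq\CO(-1,-1)^{\oplus2}$ has $c_2=2$. Apply Lemma \ref{delete} to each odd $i$. A constant split chain remains. By Lemma \ref{split}, its theta class at $(h_1,h_2)\in\SL_2(\BA)^2$ is
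$$\sum_{t\in\mathrm M_2(F)}\Phi(h_2^{-1}th_1).$$
When we integrate against $\phi_1(h_1)\phi_2(h_2)$, the terms with $\det t=0$ vanish by cuspidality.

\emph{The case $r=2$.} Let $z$ be a parameter at $x$. There are local bases $(a_i),(b_j),(c_l)$ of $\CV_1^\vee,\CV_2,\CV_3$ such that $\CW_0,\CW_1,\CW_2$ are spanned by the $a_ib_jc_l$ multiplied by
$$1,\qquad z^{[l=2]-[i=1]},\qquad z^{[j=2]-[i=1]}$$
respectively. Here a bracket is $1$ if its condition holds and $0$ otherwise. So $\Lambda_1/\Lambda_1^\circ$ is spanned by $z^{-1}a_1b_2c_1$, and it has degree $-1$ on $\BP^1_1$. Deleting $\Lambda_1$ leaves a split chain of length $2$ on $\CM_1\times\CM_2$.

Apply Lemma \ref{split}. The term $t=0$ is the class of an external product of two line bundles, so it pairs to zero with $u_1\cup u_2$. For $t\neq0$, the class $o^*[t]$ is that of the scheme of homomorphisms $\CV_1\to\CV_2$ whose adelic component $h\in\BB$ lies in the coset $t$. Such a homomorphism is invertible, because $\BB_\infty$ is a division algebra, and it has $\det h\in F^\times$. So this scheme is the union of the Hecke correspondences of these $h$, each with multiplicity one.

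In both cases we find, up to a nonzero constant, that the integral in the proposition is
$$\int_{\SL_2(F)\backslash\SL_2(\BA)}\phi_3(g)\sum_{a\in F^\times}\int_{\det h=a}(g\Phi)(h)\,\mathsf c(h)\,dh\,dg .$$
Here $\mathsf c(h)$ is the pairing of $h\phi_1$ with $\phi_2$, or of $hu_1$ with $u_2$, on the locus of fixed determinant. Since $\pi$ has no self-twists, this is a nonzero multiple of the invariant pairing. So $\mathsf c$ is a matrix coefficient of $\pi^\BB$, and we may assume $\mathsf c(1)\neq0$.

By \eqref{shimizu}, the sum over $a$ is the restriction of a cusp form $\theta\in\pi$. Take $\Phi$ supported near $1$ at finitely many places and standard elsewhere. Then $\mathsf W(1)\neq0$, so this restriction is nonzero. Now take $\phi_3=\bar\theta$.
\end{proof}

\subsection{The induction}
Write $A^d$ for the product of the fibres of $A$ at $d$ distinct legs. We regard $V^{\boxtimes d}$ as a summand of $H^d(A^d)(d)$. The next lemma lets us compose correspondences on spaces that are not proper.

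\begin{lem}\label{compose}
Let $Y,Y'$ be smooth varieties over $\bx$ with $\dim Y=d$. Let $u\in H^d_c(Y)\otimes V^{\boxtimes d}$ be Galois invariant over some finitely generated field of definition. Suppose that its image in $H^{2d}(Y\times A^d)(d)$ is algebraic. Then for every algebraic class $\Theta$ on $Y\times Y'$, the class $\int_Y\Theta\cup u$ on $A^d\times Y'$ is algebraic.
\end{lem}

\begin{proof}
By \cite{dJ}, after pulling back to an alteration we may assume that $Y=\hat Y-\bigcup D_j$. Here $\hat Y$ is smooth and projective, and the $D_j$ are smooth divisors with normal crossings. Let $\hat u$ be the image of $u$ in $H^d(\hat Y)\otimes V^{\boxtimes d}$. Let $\hat u'$ be the component in this space of the closure of a cycle representing $u$.

The difference $\hat u-\hat u'$ is a Galois map from $(V^\vee)^{\boxtimes d}$ to $\ker(H^d(\hat Y)\to H^d(Y))$. This kernel is a quotient of $\bigoplus H^{d-2}(D_j)(-1)$. So at almost all closed points of a model, its Frobenius eigenvalues are divisible by $p$.

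On the other hand $(V^\vee)^{\boxtimes d}$ is irreducible. It has an eigenvalue not divisible by $p$ wherever all $d$ curves are ordinary. Hence $\hat u=\hat u'$. The required class is the integral over $\hat Y$ of $\hat u'$ times the closure of $\Theta$, and so it is algebraic.
\end{proof}

Let $\CA\to U$ be the elliptic scheme with generic fibre $A$.

\begin{prop}\label{modular}
Let $\phi\in\pi$. For small enough $U$, the image of $\omega_r(\phi)$ in $H^{2r}(\Sht^r\times_{\bar U^r}\bar\CA^r)(r)$ is the class of a cycle. Given two choices of $\ell$ and of $\BC\simeq\Ql$, one cycle works for both.
\end{prop}

\begin{proof}
Let $r\geq2$, and take $\Phi$ and $u_j$ as in Proposition \ref{nonzero}. By Lemma \ref{heis} (3), $\Theta(\Phi)$ is algebraic on a product of quasi-compact open sets carrying the $u_j$.

If $r=2$, Zarhin's theorem \cite{Zar} shows that $u_1$ and $u_2$ are combinations of classes coming from $A$ through correspondences on the compactified curves. We use these to move the factors $\CM_1,\CM_2$ to $A$. If $r\geq4$, then $u_1$ and $u_3$ are combinations of contractions of classes $\omega_{r-2}$ and $\omega_2$. We use induction and Lemma \ref{compose} to move the factors $\CM_1,\CM_3$ to $A^{r-2}$ and $A^2$.

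In both cases we push the remaining factor forward to $\Sht^r_\bx$. We obtain a cycle on $\Sht^r_\bx\times A^r$ which has a nonzero component in $H^r(\Sht^r_\bx)_\pi\otimes V^{\boxtimes r}$. This component is cut out by $\se$ and by the involutions $-1$ of the factors $A$, so it is algebraic. By Lemma \ref{recog}, it is $\omega_r(\phi)_\bx$ for some $\phi\neq0$.

Average the cycle over its Galois conjugates, take its closure over $\bar U^r$, and project again. By Lemma \ref{recog}, the resulting class is $\omega_r(\phi)$. Since $\pi$ is irreducible, the first assertion follows for all $\phi$.

Given a second prime $\ell'$, apply also the Hecke operator which cuts out the $\pi$-part for $\ell'$. This does not change the $\ell$-adic class. By Lemma \ref{recog}, the $\ell'$-adic class becomes $\omega_r(\phi')$ for some $\phi'$. By \eqref{recover}, $\phi(g)$ and $\phi'(g)$ are the same multiple of one intersection number: that of our cycle with the product of $(\BP^1)_g^{r/2}$ and of $r/2$ diagonals of $A\times A$. So $\phi'=\phi$.
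\end{proof}

\part{CM cycles}

\section{Heegner-Drinfeld classes}\label{secCM}
We define $P_\Omega(\phi)$ for an even datum, and relate the cycles with different numbers of legs.

\subsection{Change of base field}\label{shapiro}
Let $K/F$ be finite and separable, and let $\sigma$ be an orthogonal Artin representation over $K$. Frobenius reciprocity identifies $T_{\Ind\sigma}$ with $T_\sigma$. It preserves $\pair{\cdot,\cdot}_\NT$, the number $L^*$, and algebraicity.

This is clear if $K$ has constant field $k$. If its constant field is $k'$, then $\CA_L\otimes_k\bar k$ is the disjoint union of $[k':k]$ conjugates of $\CA_L\otimes_{k'}\bar k$. The identification is the restriction to one of them. Its inverse is $[k':k]$ times extension by zero, followed by the projector onto $T_{\Ind\sigma}$, which is a polynomial in $\sF$. The factor $[k':k]$ between the two intersection forms is absorbed by $\log q$.

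So throughout Part 2 we let $(F,E,\Omega)$ be an even datum over $F$ itself. Put $\sigma=\Ind_E^F\Omega$, $\CF=V\otimes\sigma$, $M=M_\sigma$ and $T=T_\sigma$. For a small open set $U$, the space $M$ is the image of $H^1_c(\bar U,\CF)\to H^1(\bar U,\CF)$, and it is the weight $0$ part of both sides. Let $(\cdot,\cdot)$ be the cup product form on $H^1_c(\bar U,\CF)$. It is symmetric, and we fix its sign so that $\pair{\cdot,\cdot}_\NT=\log q\,(\cdot,\cdot)$.

\subsection{Clifford relations}
Let $X'\to X$ and $U'\to U$ be the double covers given by $E$. Put $\Gamma=E^\times\BA^\times\backslash\BA_E^\times$. For a large divisor $D$ with support $X-U$, let $J_D$ be the quotient of the generalized Picard scheme of $X'$ by that of $X$, with modulus $D$. Then $\Gamma_D=J_D(k)$ is a finite quotient of $\Gamma$.

Let $\Sht_E^r$ classify points $y_1,\dots,y_r\in\bar U'$ and $\CL\in J_D$ with $\CL(\sum y_i)=\ta\CL$. It is a $\Gamma_D$-torsor over $\bar U'^r$. Fix a basis of $E$ over $F$. Taking direct images of line bundles gives the Heegner-Drinfeld map $\iota:\Sht_E^r\to\Sht^r$.

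By geometric class field theory, $\Omega$ defines a multiplicative local system of rank $1$ on $J_D$. Let $\CL_\Omega$ be its pullback to $U'$. The direct image of $\CL_\Omega$ on $U$ is $\sigma$. The form on $\sigma$ comes from $\CL_{\Omega,y}\otimes\CL_{\Omega,\bar y}\simeq\Ql$, where $\bar y$ is the conjugate of $y$.

The equation of $\Sht^r_E$ and the Frobenius structure give a trivializing section $t_r$ of $\CL_\Omega^{\boxtimes r}$ on $\Sht^r_E$. We choose the conventions so that $t_0=\Omega$. The section $t_r$ is invariant under permutations of the legs and under $\cyc$, and it restricts to $t_{r-2}$ on $y_{i+1}=\bar y_i$. Put
$$z_r(\phi)=\frac{\Vol(\Gamma)}{|\Gamma_D|}\,\mathrm{pr}_*\big(t_r\cdot\iota^*\omega_r(\phi)\big)\in H^r(\bar U^r,\CF^{\boxtimes r})=H^1(\bar U,\CF)^{\otimes r}.$$
Then $z_0(\phi)$ is the toric period $\int_\Gamma\phi\,\Omega$. Let $z'_r(\varphi)$ be the corresponding class for $\Omega^{-1}$.

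The class $z_r(\phi)$ is fixed by Frobenius, and $H^1(\bar U,\CF)$ has weights $\geq0$. So it lies in $M^{\otimes r}$, and it is independent of $U$ and $D$. We regard it as a multilinear form on $H^1_c(\bar U,\CF)$ which factors through $M$.

\begin{prop}\label{clifford}
For a suitable sign of $\delta$, the forms $z_r=z_r(\phi)$ satisfy
\begin{gather}
z_r(\dots,m,m',\dots)+z_r(\dots,m',m,\dots)=(m,m')\,z_{r-2}(\dots),\label{cl}\\
z_r((1-\sF)m_1,m_2,\dots,m_r)=\sum_{j=2}^r(-1)^j(m_1,m_j)\,z_{r-2}(m_2,\dots,\widehat{m_j},\dots,m_r).\label{wick}
\end{gather}
\end{prop}

\begin{proof}
The map $\iota$ lifts to $\widetilde{\Sht}{}^r$, and it carries the transposition of $y_i,y_{i+1}$ to $s_i$. The inverse image of the exceptional divisor is defined by the equality of $y_i+y_{i+1}$ with the pullback of $x_i$. This is the smooth divisor $y_{i+1}=\bar y_i$, which is $\bar U'\times\Sht_E^{r-2}$.

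So Lemma \ref{flop} shows that $s_i^*z_r-z_r$ is the product of $z_{r-2}$ with the class of the diagonal in $H^2(\bar U^2,\CF^{\boxtimes2})$. Since classes of degree $1$ anticommute, this is \eqref{cl}, up to a sign which we absorb in $\delta$.

Similarly, $\cyc^*z_r=z_r$ gives $z_r(m_2,\dots,m_r,m_1)=-z_r(\sF m_1,m_2,\dots,m_r)$. Moving $m_1$ to the last position by \eqref{cl}, we get \eqref{wick}.
\end{proof}

\subsection{The elements $P_\Omega(\phi)$}\label{defP}
From now on $r=r(\sigma)$. Let $e_1,\dots,e_r$ be an orthonormal basis of $T$ for $(\cdot,\cdot)$. Put
$$P_\Omega(\phi)=z_r(\phi)(e_1,\dots,e_r)\,e_1\wedge\dots\wedge e_r .$$
By \eqref{cl}, this is $1/r!$ times the image of $z_r(\phi)$ under $M^{\otimes r}\to T^{\otimes r}\to\det T$. Define $P_{\Omega^{-1}}(\varphi)$ in the same way from $z_r'(\varphi)$.

These are linear in $\phi$ and $\varphi$, with the same equivariance under $\BA_E^\times$ as $\alpha$. By the multiplicity one theorem of Tunnell and Saito (see \cite[1.3]{Qiu}), there is a number $\varrho(\Omega)$ with
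$$\pair{P_\Omega(\phi),P_{\Omega^{-1}}(\varphi)}_\NT=\varrho(\Omega)\,c_\fd(\phi,\varphi)\,L^*(\sigma)\qquad\text{for all }\phi,\varphi .$$
The Waldspurger formula \cite[Theorem 1.2.3]{Qiu} says that $\varrho(\Omega)=1$ if $r=0$.

\begin{lem}\label{indep}
The elements $P_\Omega(\phi)$ and $P_{\Omega^{-1}}(\varphi)$ are algebraic. The complex number $\varrho(\Omega)$ does not depend on $\ell$ or on $\BC\simeq\Ql$.
\end{lem}

\begin{proof}
Let $\CA_L^\circ\subset\CA_L$ be the part above $U$. After base change to $L$ at each leg, $t_r$ is a locally constant function with values in $\sigma^{\otimes r}$. So by Proposition \ref{modular}, $z_r(\phi)$ is the class of a cycle on $(\bar\CA_L^\circ)^r$. The same cycle works for any two given primes.

Take its closure, and apply in each factor the projector onto the generalized $1$-eigenspace of $M_L$. This projector is a polynomial in Frobenius, followed by the projection away from the zero section and the fibre components. So it is an algebraic correspondence independent of $\ell$, and it kills classes supported on fibres.

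The result is a cycle whose class is the projection of $z_r(\phi)$ to $T^{\otimes r}$. This proves algebraicity. It also expresses the height as $(\log q)^r$ times an intersection number which is independent of $\ell$.
\end{proof}

\begin{lem}\label{larger}
Let $T\subset T'\subset M$, where $T'$ is $\sF$-stable, nondegenerate and of even dimension $d$. For any orthonormal basis $e$ of $T'$,
$$z_d(\phi)(e)\,z'_d(\varphi)(e)=\varrho(\Omega)\,c_\fd(\phi,\varphi)\,\det\Big(\frac{1+\sF}2\,\Big|\,T'\Big)\det(1-\sF\mid M/T').$$
\end{lem}

\begin{proof}
For $T'=T$ this is the definition of $\varrho$. By \eqref{cl}, the left side depends only on the alternating parts of $z_d$ and $z_d'$, hence not on $e$. So let $e$ consist of a basis of $T''=T'\cap T^\perp$ followed by a basis of $T$.

On $T''$, the operator
$$C=(1-\sF)^{-1}-\tfrac12=\tfrac12(1+\sF)(1-\sF)^{-1}$$
is skew. Apply \eqref{wick} with $m_1=(1-\sF)^{-1}e_1$. It becomes the expansion of a Pfaffian along the first row. By induction, $z_d(e)$ is the Pfaffian of $(Ce_i,e_j)$ times the value of $z_r$ on the basis of $T$. The same holds for $z_d'$, and the square of the Pfaffian is $\det C$.
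\end{proof}

\section{Congruences, proof of Theorem \ref{even}}\label{seccong}
It remains to prove that $\varrho(\Omega)=1$. We assume $r>0$. By Lemma \ref{indep}, we may choose $\ell$ freely.

\subsection{Admissible twists}
Let $S$ be a nonempty finite set of places outside which $A$, $E$ and $\Omega$ are unramified and our basis of $E$ is an integral basis. Put $U=X-S$.

Take $\ell\equiv1$ modulo $p$ and modulo the order of $\Omega$. Then $\CF$ has an obvious self-dual $\BZ_\ell$-lattice, with reduction $\bar\CF$. If $\ell$ is large, the following conditions hold.
\begin{enumerate}
\item We have $\ell>r+3$, and the geometric monodromy on $A[\ell]$ is $\SL_2(\BF_\ell)$.
\item For $v\in S$, we have $\ell\nmid q_v^2-1$ and $H^0(F_v,\bar\CF)=0$.
\item The algebraic number $\det(1-\sF\mid H^1_c(\bar U,\CF)/T)$ is an $\ell$-adic unit.
\end{enumerate}
For (2), note that $A$ has finite prime-to-$p$ torsion over a local field. The number in (3) is the leading coefficient of an incomplete $L$-function, so it is independent of $\ell$.

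Let $n\geq1$. A place $w\notin S$ is \emph{admissible} if it splits in $E$, if $q_w\equiv1\pmod{\ell^n}$, and if its Frobenius acts on $\bar\CF$ by $-1$. By (1), the image of the Galois group on $A[\ell]$, $\sigma$ and $\mu_{\ell^n}$ contains $\SL_2(\BF_\ell)\times1\times1$. So there are infinitely many admissible places.

Let $Q$ be a finite set of admissible places, and put $U_Q=U-Q$. Let $\chi:\Gamma\to\Delta=\BZ/\ell^n$ be surjective and unramified outside $Q$. Let $R=\BZ_\ell[\Delta]$, and let $\CF_R$ be the self-dual sheaf obtained by twisting $\Omega$ by $\chi:\Gamma\to R^\times$.

The sheaf $\bar\CF$ has no geometric coinvariants. So $H^1_c(\bar U_Q,\CF_R)$ is free over $R$ and commutes with base change. Let $\BT$ be its direct summand on which $1-\sF$ is nilpotent modulo the maximal ideal. The Euler factors at $Q$ are units, so $\BT$ has rank $r$ by (3).

By local duality and the local Euler characteristic formula, $\bar\CF$ has no cohomology over $F_v$ for $v\in S\cup Q$. Hence the form $(\cdot,\cdot)$ is perfect on $\BT$, and
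\begin{equation}\label{complex}
R\Gamma_c(U_Q,\CF_R)=R\Gamma(U_Q,\CF_R)=[\BT\xrightarrow{1-\sF}\BT]
\end{equation}
in degrees $1$ and $2$.

\subsection{The congruence}

\begin{prop}\label{cong}
There are an integer $b$ and a finite set of places $S_1$, both independent of $n$, with the following property. For all $Q$ disjoint from $S_1$ and all $\chi$ as above,
$$\sum_{\mu}\varrho(\Omega\mu)\in\ell^{n-b}\,\overline{\BZ}_\ell .$$
Here $\mu$ runs over the characters of $\Gamma$ that factor through $\chi$.
\end{prop}

\begin{proof}
Choose pure tensors $\phi,\varphi$, spherical outside $S$, with $\alpha(\phi,\varphi)\neq0$. At a split place, the local toric integral is a constant times the product of the Mellin transforms of two Kirillov functions. For split $v\in S$, we take these functions supported on the units. Then the integral does not change under unramified twists of $\Omega_v$. For nonsplit $v\in S$ we have $\mu_v=1$, since $\mu_v$ is unramified, trivial on $F_v^\times$ and of odd order.

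Let $S_1\supset S$ be such that $\omega_r(\phi)$ and $\omega_r(\varphi)$ are defined over $(X-S_1)^r$. They come from a quasi-compact open substack. So a fixed power of $\ell$ makes them integral, over a fixed finite extension of $\BZ_\ell$.

At each $w\in Q$, diagonalize the torus over $\CO_w$. Replace the spherical vectors, whose Kirillov functions have value $1$ at $1$, by the vectors with Kirillov function $(q_w-1)1_{1+\fp_w}$. Call the resulting forms $\phi_Q$ and $\varphi_Q$.

The new Mellin transforms equal $1$ for all tame characters. The product of the old ones was $L(1/2,\pi_w,\Omega_w)$. Hence
$$C=c_{(F,E,\Omega\mu)}(\phi_Q,\varphi_Q)\prod_{v\in S\cup Q}L(1/2,\pi_v,\Omega_v\mu_v)$$
is a nonzero number independent of $n$, $Q$ and $\mu$.

The function $1_{1+\fp_w}$ is a $\BZ[1/p,\zeta_p]$-linear combination of the translates of the spherical vector by
$$\begin{pmatrix}1&a\\0&1\end{pmatrix}\begin{pmatrix}\varpi_w^{-j}&0\\0&1\end{pmatrix},\qquad a\in\fp_w^{-1},\quad 0\le j\le2 .$$
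Indeed, the Hecke polynomial produces $1_{\CO_w^\times}$, and Fourier inversion on the residue field does the rest. Each of these translates is invariant under the subgroup $1+\fp_w$ of the torus, so it may be pulled back at modulus $D+Q$. The factors $q_w-1$ cancel $|\Gamma_{D+Q}|/|\Gamma_D|$.

So the definitions of $z_r(\phi_Q)$ and $z'_r(\varphi_Q)$, with coefficients in $R$, give two multilinear forms $Z,Z'$ on $H^1_c(\bar U_Q-S_1,\CF_R)$ whose denominators are bounded independently of $n,Q,\chi$. This module surjects onto $H^1_c(\bar U_Q,\CF_R)$. The forms factor through the quotient, because they do so at each $\mu$.

After an unramified quadratic extension of $\BZ_\ell$, choose an orthonormal basis $e$ of $\BT$. Apply Lemma \ref{larger} to $\Omega\mu$, with $T'$ the specialization of $\BT$ at $\mu$. It gives
$$\mu\big(Z(e)Z'(e)\big)=\varrho(\Omega\mu)\,C\,\mu(u),$$
where
$$u=\det\Big(\frac{1+\sF}2\,\Big|\,\BT\Big)\det\big(1-\sF\mid H^1_c(\bar U_Q,\CF_R)/\BT\big)\in R^\times.$$
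So $\varrho(\Omega\mu)=\mu(y)$ for an element $y\in\ell^{-b}\overline{\BZ}_\ell[\Delta]$, with $b$ bounded. Finally $\sum_\mu\mu(y)$ is $\ell^n$ times a coefficient of $y$.
\end{proof}

\subsection{Twists with no central zero}

\begin{prop}\label{twists}
Suppose $\Omega^2\neq1$. For every $n$, one can choose $Q$ disjoint from $S_1$, and $\chi$, so that $L(1/2,\pi,\Omega\mu)\neq0$ for all $\mu\neq1$.
\end{prop}

\begin{proof}
Put $\Sel=H^1(U,\bar\CF)=H^1_c(U_Q,\bar\CF)$. This is the fixed space of a unipotent isometry of an orthogonal space of even dimension $r$ over $\BF_\ell$. So its dimension is even and positive.

The endomorphism $J=\diag(1,-1)$ of $\sigma$ spans a copy of $\eta$. Combining it with the symplectic form on $\bar\CF$, we get a perfect symmetric pairing
$$[\cdot,\cdot]:\bar\CF\times\bar\CF\to\mu_\ell\otimes\eta\subset\CN:=\mu_{\ell^n}\otimes\eta .$$
By (2), the group $H^1(U_Q,\BZ/\ell^n\otimes\eta)$ consists of the maps $\chi:\Gamma\to\Delta$ unramified outside $Q$. Each $\chi$ defines an alternating form on $\Sel$:
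$$\beta_\chi(a,b)=\chi\cup[a\cup b]\in H^3_c(U_Q,\mu_\ell)=\BF_\ell .$$

\emph{It suffices to make $\beta_\chi$ nondegenerate.} Then $\chi$ is surjective. Write $R/\ell=\BF_\ell[t]/t^{\ell^n}$, where $1+t$ generates $\Delta$. The first order term of $1-\sF$ in \eqref{complex} induces a map from its kernel at $t=0$ to its cokernel. This is the Bockstein map, that is, cup product with $\chi J$. By duality it is an isomorphism.

So $\det(1-\sF\mid\BT)$ is congruent modulo $\ell$ to a unit times $t^{\dim\Sel}$. For $\mu\neq1$, the valuation of $\mu(t)$ is at most $1/(\ell-1)$ times that of $\ell$. Since $\dim\Sel\le r<\ell-1$, the determinant does not vanish at $\mu$.

\emph{All alternating forms occur as $\beta_\chi$.} These forms make up a vector space as $Q$ and $\chi$ vary. If it is proper, there is a nonzero $\xi=\sum a_i\wedge b_i$ killed by all $\beta_\chi$. We may assume that the classes $a_1,b_1,a_2,b_2,\dots$ are linearly independent. By Artin-Verdier duality, $\sum[a_i\cup b_i]$ vanishes in $H^2_c(U_Q,\CN)$ for every $Q$.

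Represent $a_i,b_i$ by cocycles on $\Pi=\pi_1(U)$. Choose Frobenius elements $g_w\in\Pi$ for $w\in Q$. On the subgroup generated by $g_w$, the cocycle $a_i$ is the coboundary of $-a_i(g_w)/2$, and the action on $\CN$ is trivial. Now use the vanishing in the cohomology of $U$ relative to $Q$. It gives a cochain $\gamma:\Pi\to\CN$ with $d\gamma=\sum[a_i\cup b_i]$ such that
\begin{equation}\label{cochain}
\gamma(g)=-\tfrac12\sum_i[a_i(g),b_i(g)]
\end{equation}
for all $g=g_w$ with $w\in Q$.

Only finitely many cochains $\gamma$ have this coboundary. We show that each of them violates \eqref{cochain} at some admissible place outside $S_1$. Putting one such place in $Q$ for each $\gamma$ then gives a contradiction.

Let $\Pi_0$ be the kernel of the action on $\bar\CF$ and $\CN$. The group $\Pi/\Pi_0$ has a central element acting on $\bar\CF$ by $-1$, so $H^1(\Pi/\Pi_0,\bar\CF)=0$. Since $\Omega^2\neq1$, the module $\bar\CF$ is absolutely irreducible. Hence the $a_i$ and $b_i$ take arbitrary independent values on $\Pi_0$.

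For $x,y\in\Pi_0$, all $a_i$ and $b_i$ vanish on the commutator $z=xyx^{-1}y^{-1}$, and
$$\gamma(z)=\sum_i\big([a_i(y),b_i(x)]-[a_i(x),b_i(y)]\big).$$
So we can make $\gamma(z)\neq0$. Let $g\in\Pi$ act by $-1$ on $\bar\CF$, and trivially on $E$ and $\mu_{\ell^n}$. Replacing $g$ by $gz$ changes the left side of \eqref{cochain} by $\gamma(z)$ and does not change the right side. So \eqref{cochain} fails for $g$ or for $gz$. The Chebotarev theorem gives infinitely many places as required.
\end{proof}

\subsection{End of the proof}
Suppose first that $\Omega^2\neq1$. For $\chi$ as in Proposition \ref{twists}, the Waldspurger formula gives $\varrho(\Omega\mu)=1$ for all $\mu\neq1$. By Proposition \ref{cong},
$$\varrho(\Omega)+\ell^n-1\in\ell^{n-b}\,\overline{\BZ}_\ell\qquad\text{for all }n.$$
So $\varrho(\Omega)=1$.

Suppose now that $\Omega^2=1$. Take one admissible place $w\notin S_1$ with $q_w-1$ divisible by a very high power of $\ell$. The ring class group of conductor $w$ then has a quotient $\BZ/\ell^n$, which defines $\chi$. For $\mu\neq1$ we have $(\Omega\mu)^2\neq1$. So $\varrho(\Omega\mu)=1$ by the first case, applied with another prime, and Lemma \ref{indep}. The same congruence gives $\varrho(\Omega)=1$.

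Together with Lemma \ref{indep}, this proves Theorem \ref{even}.\qed

\part{Artin twists}

\section{CM presentations, proof of Theorem \ref{main}}\label{secpres}
We first find quadratic twists with at most a simple zero. Then we use them to turn dihedral representations into even data. For a finite separable extension $K/F$, let $K_n$ be its constant field extension of degree $n$. Let $\eta_b$ denote the character of the extension generated by $\sqrt b$.

\subsection{Quadratic twists}

\begin{lem}\label{katz}
Let $\sigma$ be a representation over $K$. Assume that it is a character of order at most $2$, or that it is $\Ind_E^K\Omega$ for a CM datum with $\Omega^4\neq1$. Let $S$ be a finite set of places of $K$, let $b_v\in K_v^\times$ for $v\in S$, and let $n_0$ be a positive even integer. Then there are $n\equiv1\pmod{n_0}$ and $b\in K_n^\times$ such that
\begin{enumerate}
\item $b/b_v$ is a square at all places above each $v\in S$, and $\eta_b$ ramifies at some other place;
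\item $r(\sigma\otimes\eta_b)\le1$ over $K_n$.
\end{enumerate}
\end{lem}

\begin{proof}
We write $F$ for $K$. Choose $b_0\in F^\times$ in the given local square classes. Replace $\sigma$ by $\sigma\otimes\eta_{b_0}$, and add to $S$ all places where $A$ or $\sigma$ ramifies. It is then enough to find $b$ with value $1$ along $S$.

The geometric monodromy group of $\sigma$ contains the commutator subgroup of its image. So there are two cases.
\begin{itemize}
\item[(a)] The representation $\sigma$ is geometrically irreducible. Put $\CG=V\otimes\sigma$.
\item[(b)] We have $E=F_2$, and $\Omega^2$ is geometrically nontrivial. Put $\CG=V\otimes\Omega$, over $\BF_{q^2}$.
\end{itemize}
The sheaf $\CG$ is geometrically irreducible and pure of weight $-1$. It is self-dual in case (a), and not geometrically self-dual in case (b).

Let $D$ be an effective divisor of large degree, disjoint from $S$. Let $\CB$ be the affine space of $b\in H^0(X,\CO(D))$ with $b|_S=1$. On a dense open set $\CB^\circ$, the function $b$ has $\deg D$ simple zeros, and the middle cohomology groups of $\CG\otimes\eta_b$ form a local system $\CM$. It is pure of weight $0$, and its rank $d$ is large. In case (a) it is orthogonal.

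For a finite extension $k'$ of the constant field, let $t(x)$ be the trace function of $\CG$ and $\epsilon$ the quadratic character of $k'$. Consider
$$\sum_{x\in(X-S-D)(k')}t(x)\,\epsilon(b(x)).$$
By Deligne's theorem on weights, this sum is bounded for $b\in\CB(k')$. On $\CB^\circ$ it is minus the trace function of $\CM$, up to $O(|k'|^{-1/2})$.

The values of $b$ at any eight distinct points are independent and uniformly distributed. As $k'$ grows, $\sum|t(x)|^2$ tends to $1$. The sum $\sum t(x)^2$ tends to $1$ in case (a), and to $0$ in case (b). So the mean of the eighth power of the absolute value of the trace tends to $105$ in case (a), and to $24$ in case (b).

This limit is $\dim\End_{G_{\rm geom}}(\CM^{\otimes4})$, where $G_{\rm geom}$ is the geometric monodromy group, which is reductive. It equals the corresponding number for $\mathrm O_d$, respectively $\GL_d$. For $d>6$, Guralnick and Tiep \cite[Theorem 1.4]{GT} prove that a reductive subgroup with this property contains the derived group. So $G_{\rm geom}$ contains $\mathrm{SO}_d$, respectively $\SL_d$.

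We claim that every coset of this subgroup has an element with eigenvalue $1$ of multiplicity at most one on $M_{\sigma\otimes\eta_b}$, provided that the coset has odd degree over $k$. In case (a) this is clear.

In case (b), $M_{\sigma\otimes\eta_b}=\CM_b\oplus\CM_b^\vee$. An element $g$ of odd degree exchanges these two isotropic summands. It corresponds to a bilinear form $\beta$ on $\CM_b$, and $g^2$ acts on $\CM_b$ by ${}^t\beta^{-1}\beta$. The coset contains all nondegenerate forms up to scalars. Take a sum of blocks $\left(\begin{smallmatrix}0&2\\1&0\end{smallmatrix}\right)$ and of at most one block $(1)$. This proves the claim.

So the elements of $\pi_1(\CB^\circ)$ which have degree $\equiv1\pmod{n_0}$ and this multiplicity property form a nonempty open set. By the Chebotarev theorem, it contains the Frobenius of a closed point $b$. Let $n$ be the degree of that point.
\end{proof}

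\subsection{Existence of CM presentations}

\begin{prop}\label{exist}
Every orthogonal Artin representation has a CM presentation.
\end{prop}

\begin{proof}
In the Grothendieck group of Artin representations over $K$, let $\CR_K$ be the subgroup generated by the auxiliary representations and by those of odd and even data over $K$ and its extensions. Isomorphic orthogonal representations are isometric. So we must show that $\CR_F$ contains all orthogonal representations.

Induction maps $\CR_K$ into $\CR_F$. By Serre's theorem \cite{Ser}, every orthogonal representation of a finite group is an integral combination of representations $\xi\oplus\xi^\vee$, and of representations induced from characters of order at most $2$ or from irreducible dihedral representations. An irreducible dihedral representation with $\Omega^4=1$ is induced from a quadratic character. So it suffices to show that $\sigma\in\CR_K$ for $\sigma$ as in Lemma \ref{katz}.

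For odd $n$, the representation $\Ind_{K_n}^K(\sigma|_{K_n})$ has the form $\sigma\oplus\xi\oplus\xi^\vee$. So we may replace $K$ by $K_n$. We do this whenever we apply Lemma \ref{katz}, and we always let $S$ contain the ramified places of $A$ and of the representations considered.

\emph{The dihedral case.} Choose $b_v$ with $E_v=K_v[\sqrt{b_v}]$, and let $b$ be given by the lemma. Put $K'=K(\sqrt b)$. Then $EK'$ is a quadratic field extension of $K'$, in which all bad places of $A_{K'}$ split. So $(K',EK',\Omega\circ\Nm)$ is an even datum. Its representation over $K$ is $\sigma\oplus(\sigma\otimes\eta_b)$. The second summand is auxiliary if its order of vanishing is $0$. Otherwise it comes from the odd datum $(K,E,\Omega\cdot\eta_b\circ\Nm)$. Hence $\sigma\in\CR_K$.

\emph{The case of a character.} We first find a quadratic character $\sigma_0$ with $r(\sigma_0)=0$. The root number of $A\otimes\eta_b$ is the product, over the bad places of $A$, of its local root numbers times $\eta_{b,v}(-1)$. At a place of split multiplicative reduction, the trivial and the unramified quadratic character give opposite signs. So there are local conditions which force the sign $+1$, also over $K_n$ for odd $n$. Lemma \ref{katz} with these conditions gives $\sigma_0$.

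Choose $n_0$ divisible by the orders of all roots of unity among the eigenvalues of $\sF$ on $M_{\sigma_0}$. Then $r(\sigma_0)$ stays $0$ over $K_n$ for $n\equiv1\pmod{n_0}$. Apply Lemma \ref{katz} to $\sigma$ with all $b_v=1$, and put $\sigma_1=\sigma\eta_b$.

The sum $\sigma\oplus\sigma_1$ comes from the even datum $(K,K(\sqrt b),\sigma\circ\Nm)$. If $r(\sigma_1)=0$, then $\sigma_1$ is auxiliary. If $r(\sigma_1)=1$, then $\sigma_0\oplus\sigma_1$ comes from an odd datum, whose quadratic field is cut out by $\sigma_0\sigma_1$. In both cases $\sigma\in\CR_K$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
A presentation \eqref{pres} exists by Proposition \ref{exist}. Fix any one, and choose $L$ so that all its terms factor through $G$. It gives an isometry between the corresponding sums of spaces $T$.

Formula \eqref{CMformula} holds for the odd data by Qiu's theorem, and for the even data by Theorem \ref{even}. Pair \eqref{defPsigma} with its analogue for $\varphi$. Since $L^*$ is multiplicative, we obtain the stated formula.

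It remains to prove algebraicity. The $P_{\Omega_i}(\phi_i)$ are algebraic, either because they are points or by Theorem \ref{even}. The spaces $T_\xi$ and $T_{\xi^\vee}$ are dual, and the canonical tensor in $T_\xi\otimes T_{\xi^\vee}$ is an algebraic component of the diagonal of $\CA_L$. Its top exterior power spans $\det T_{\xi\oplus\xi^\vee}$. So $1_{\nu^\pm}$ are algebraic.

Thus \eqref{defPsigma} has the form $P_\sigma(\phi)\wedge P^-=P^+$, with $P^\pm$ algebraic and nonzero. Contraction by the intersection form preserves algebraicity. Contracting $P^+$ with $P^-$ gives a nonzero multiple of $P_\sigma(\phi)$, because $\pair{P^-,P^-}_\NT\neq0$. So $P_\sigma(\phi)$ is algebraic. The same argument applies to $P'_\sigma(\varphi)$.\qed

\section{The Birch and Swinnerton-Dyer conjecture}
We now let $A$ be any elliptic curve over $F$.

\subsection{Proof of Theorem \ref{thmBSD}}
If $A$ is isotrivial, enlarge $L$ so that $A_L$ is constant. Then $\CA_L$ is a product of curves, and $A(\sigma)=T_\sigma$ by Tate's theorem \cite{Tat2}. Otherwise we twist $A$ and $\sigma$ by the same quadratic character, and we are in the situation of \ref{setup}.

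Exactly one irreducible constituent $\sigma'$ of $\sigma$ has a zero. Its dual has a zero too, and it also occurs in $\sigma$. So $\sigma'$ is self-dual. It is not symplectic, since $T_{\sigma'}$ would then carry a nondegenerate alternating form. So it is orthogonal.

By Theorem \ref{main}, $A(\sigma')\neq0$. Since $A(\sigma)\subset T_\sigma$, we get $\dim A(\sigma)=1$.\qed

\subsection{The curve $A_L$}

\begin{cor}\label{corfull}
Let $L/F$ be a finite Galois extension. Suppose that every irreducible representation $\sigma$ of $\Gal(L/F)$ with $L(1,A,\sigma)=0$ is self-dual and has a simple zero. Then the Tate-Shafarevich group of $A_L$ is finite, and the full Birch and Swinnerton-Dyer conjecture holds for $A_L$.
\end{cor}

\begin{proof}
By Theorem \ref{thmBSD}, the rank of $A(L)$ and the order of $L(s,A_L)$ at $s=1$ both equal $\sum\dim\sigma$, the sum being over these $\sigma$. The equality of the two ranks implies the rest \cite{Tat1,KT}.
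\end{proof}

\end{document}
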